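# Margulis numbers with and without number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shalen proved that all but finitely many closed orientable hyperbolic 3-manifolds with a given trace field admit 0.34 as a Margulis number. We identify the supremum of the constants for which this holds, and show that it lies between 1.107 and 1.159. In particular it exceeds log 3. With no hypothesis on the trace field, we show that all but finitely many orientable hyperbolic 3-manifolds admit 3/4 as a Margulis number; the previous constant was 0.29.

## 1. Introduction

A *Kleinian group* is a discrete subgroup of $G=\mathrm{PSL}_2(\mathbb C)$. A *manifold* is a quotient $M=\mathbb H^3/\Gamma$ by a torsion-free Kleinian group, counted up to isometry. Write $d_P(x)=d(P,xP)$. Let $\mu(M)$ be the infimum of $\max(d_P(x),d_P(y))$ over $P\in\mathbb H^3$ and non-commuting $x,y\in\Gamma$. Thus $\mu>0$ is a Margulis number for $M$ exactly when $\mu\le\mu(M)$.

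### Previous results

*With a number field.* Shalen [S1] proved that $\mu(M)\ge0.34$ for all but finitely many closed $M$ with a given trace field. He also proved that, for each $\mu<\log3=1.0986\ldots$, the manifolds with $\mu(M)<\mu$ have bounded volume [S3]. Jeon's preprint [Je] shows that only finitely many manifolds have bounded volume and bounded trace field degree. Together these replace 0.34 by any $\mu<\log 3$, for trace fields of bounded degree. The barrier comes from the log 3 theorem for free groups [CS2, ACS].

*Without a number field.* Meyerhoff [Me] proved $\mu(M)\ge0.104$ for all $M$. Culler and Shalen [CS3] proved $\mu(M)\ge0.292$ for non-compact $M$. Shalen [S2] deduced $\mu(M)\ge0.29$ for all but finitely many $M$; see [FPS] for an effective version. Goerner, Haraway, Hoffman and Trnkova [GHHT] computed $\mu=0.7744\ldots$ for the Weeks manifold, and conjecture that this is the minimum.

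### New results

Let $\mu_*$ be the infimum of $\max(d_P(x),d_P(y))$ over all $P$ and all pairs $x,y$ that freely generate a Kleinian group.

**Theorem A.**

1. $1.107<\mu_*\le\operatorname{arccosh}(7/4)<1.159$.
2. Let $0<\mu<\mu_*$ and $D\ge1$. All but finitely many finite-volume manifolds whose invariant trace field has degree at most $D$ admit $\mu$ as a Margulis number. In particular this holds for $\mu=1.107>\log3$.
3. Let $\mu>\mu_*$. There is a number field $K$ such that infinitely many closed manifolds with trace field $K$ do not admit $\mu$ as a Margulis number.

The invariant trace field is a subfield of the trace field. So $\mu_*$ is exactly the supremum of the constants for which Shalen's theorem is true.

**Theorem B.** Every non-compact manifold has $\mu(M)>3/4$. All but finitely many manifolds admit $3/4$ as a Margulis number.

The main new ingredient in Theorem B is the following.

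**Theorem C.** Let $\Gamma$ be a torsion-free Kleinian group that is not cocompact. If $x\in\Gamma$ is loxodromic and $y\in\Gamma$ does not commute with $x$, then $x$ and $y^{-1}xy$ freely generate a free group.

In particular, two conjugate elements that generate a hyperbolic knot group are peripheral. This is the hyperbolic case of a conjecture studied by Callahan [Ca], who proved it for the figure-eight knot.

The finiteness statements are not made effective here, and the endpoint $\mu=\mu_*$ in Theorem A is left open.

### Standard facts

**(F1)** A non-abelian torsion-free Kleinian group generated by two elements is either free on them or a lattice [JS, Theorem VI.4.1], [S3, §3].

**(F2)** Suppose that representations $\phi_n$ of a finitely generated group in $G$ have discrete non-elementary images and converge to $\phi$. Then $\phi$ has discrete non-elementary image, and $\ker\phi\subset\ker\phi_n$ for large $n$ [JK], [S2, §2].

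**(F3)** (Local rigidity and Thurston's deformation theory: [We], [NZ], [BP, Appendix B].) Let $\Gamma$ be a torsion-free lattice with $k\ge0$ cusps, and let $\rho_0$ be a lift of the inclusion to $\mathrm{SL}_2(\mathbb C)$. Let $m_i,l_i$ be the squares of a basis of the $i$-th cusp group. For $\rho$ near $\rho_0$, let $e^{u_i},e^{v_i}$ be the eigenvalues of $\rho(m_i),\rho(l_i)$ on a common eigenvector, with $u_i,v_i$ small. Then:

- If all $u_i$ vanish, in particular if $k=0$, then $\rho$ is conjugate to $\rho_0$.
- We have $v_i=u_i\tau_i(u_1,\dots,u_k)$, with $\tau_i$ holomorphic and $\tau_i(0)\notin\mathbb R$.
- If $k\ge1$, representations with $u_1\neq0$ occur arbitrarily near $\rho_0$.

## 2. Proof of Theorem C

We use places of a curve of representations, as in [CS1].

We may assume $\Gamma=\langle x,y\rangle$. Put $x'=y^{-1}xy$ and $A=\langle x,x'\rangle$. Since $\Gamma$ is discrete and torsion-free, $x$ and $x'$ have no common fixed point. Suppose that $A$ is not free on $x,x'$. By (F1) it is a lattice. Hence $\Gamma$ is a lattice with a cusp, and $[\Gamma:A]<\infty$.

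By (F3) there is an irreducible algebraic curve in $\mathrm{Hom}(\Gamma,\mathrm{SL}_2(\mathbb C))$ through $\rho_0$ on which some peripheral trace is non-constant. Let $E$ be a finite extension of its function field, large enough to contain the square roots used below. Let $v_0$ be a place of $E/\mathbb C$ above $\rho_0$, and write $\mathcal O_v$ for the valuation ring of a place $v$.

The tautological representation embeds $\Gamma$ in $\mathrm{PSL}_2(\mathcal O_{v_0})$, and reduction at $v_0$ recovers the Kleinian group. The words "parabolic" and "loxodromic" refer to this reduction.

Diagonalize $x$ over $\mathcal O_{v_0}$. The entries $y_{ij}$ of $y$ are then units at $v_0$, because $x$ and $x'$ share no fixed point. Choose $\nu$ with $\nu^2=-y_{11}/y_{22}$. After a further diagonal conjugation,
$$x=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad y=z\kappa,\qquad z=\begin{pmatrix}\nu&0\\0&\nu^{-1}\end{pmatrix},\qquad \kappa=i\begin{pmatrix}w&b\\b&-w\end{pmatrix},$$
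where $w^2+b^2=1$ and $\nu,w,b$ are units at $v_0$.

The involution $\kappa$ interchanges $x$ and $x'$, so it normalizes $A$. Therefore $\Lambda=\langle\Gamma,\kappa\rangle=\langle x,z,\kappa\rangle$ commensurates $\Gamma$. Put $X=\lambda^2$ and $Z=\nu^2$.

**Step 1. We have $[\Lambda:\Gamma]<\infty$, and some positive power of $Z$ is a power of $X$.**

Reduction at $v_0$ is injective on $\Lambda$. Indeed, an element $g$ of the kernel centralizes the non-elementary group $\Gamma\cap g^{-1}\Gamma g$, because reduction is injective on $\Gamma$. We show that the reduction of $\Lambda$ is discrete.

For parabolic $\pi\in\Gamma$ put $\beta(\pi)=\operatorname{tr}^2\pi-4\in E$. These functions are not all zero. Let $\beta_0$ be one of least order at $v_0$, and put
$$c(\pi)=\big|(\beta(\pi)/\beta_0)(v_0)\big|^{1/2}.$$

Two parabolics $\pi,\pi'$ with the same fixed point commute. So the traceless part of $\pi'$ is $f$ times that of $\pi$, where $f$ is a unit at $v_0$. Then $\beta(\pi')=f^2\beta(\pi)$, and $|f(v_0)|$ is the ratio of their translation lengths on an invariant horosphere. Hence, when $c(\pi)\ne0$, the horosphere on which $\pi$ translates by $c(\pi)$ depends only on the fixed point of $\pi$.

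These horospheres form finitely many $\Gamma$-orbits, each based at a cusp. So they form a locally finite family with infinitely many centres. The family is $\Lambda$-invariant: for $g\in\Lambda$, some $g\pi^ng^{-1}$ with $n\ge1$ lies in $\Gamma$, and it has the same $\beta$ as $\pi^n$. An element of $\Lambda$ close to the identity must therefore fix three given centres, and is trivial.

Thus $\Lambda$ is discrete and contains the lattice $\Gamma$ with finite index. A positive power of $z$ then lies in the centralizer of $x$ in $\Gamma$, which is infinite cyclic. This proves Step 1.

**Step 2. Let $v$ be a place at which $X(v)\in\mathbb C^*$ either equals $1$ or is not a root of unity. Then all traces of $\Lambda$ are regular at $v$.**

We have $x^n=U_nx-U_{n-1}I$, where
$$U_n=\frac{\lambda^n-\lambda^{-n}}{\lambda-\lambda^{-1}}\in\mathbb Z[\operatorname{tr}x].$$
The same formula holds for $x'$. By hypothesis, $U_n$ is a unit at $v$ for $n\ne0$.

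Let all $n_i,m_i$ be non-zero. Expanding and using induction on $k$, we see that
$$\operatorname{tr}\big(x^{n_1}x'^{m_1}\cdots x^{n_k}x'^{m_k}\big)$$
is a polynomial of degree $k$ in $\operatorname{tr}xx'$ over $\mathbb Z[\operatorname{tr}x]$, with leading coefficient $\prod U_{n_i}U_{m_i}$. If $\operatorname{tr}xx'$ had a pole at $v$, all these traces would have poles, and $A$ would be free on $x,x'$.

So $\operatorname{tr}xx'$ is regular, and hence so are all traces of $A$. Every element of $\Lambda$ has a positive power in $A$, and its trace is integral over the trace of that power. This proves Step 2.

It follows that **$X$ is non-constant**. Otherwise, since $|X(v_0)|\neq1$, Step 2 would apply at every place and all traces would be constant.

**Step 3. If $X(v)=1$, then $Z(v)=1$.**

Suppose $Z(v)=\zeta\ne1$. By Step 1, $\zeta$ is a root of unity. By Step 2, $\operatorname{tr}y=iw(\nu-\nu^{-1})$ is regular at $v$, so $w$ and $b$ are regular. Thus $\Lambda\subset\mathrm{PSL}_2(\mathcal O_v)$.

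Let $t$ be a uniformizer, and let bars denote reduction at $v$. Since $\bar x=\bar x'=1$, the group $\bar\Lambda$ is finite. Put
$$H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad H'=\kappa^{-1}H\kappa=(w^2-b^2)H+2wb\,J.$$

*Case 1: $wb$ vanishes at $v$, to order $n\ge1$.* Then $\bar\kappa$ is diagonal or antidiagonal, and $w^2-b^2\equiv\pm1 \pmod{t^{n+1}}$. Consider the matrices $H+t^nY$, modulo $t^{n+1}$ and up to sign, where $Y$ is a complex matrix with zero diagonal. Conjugation by $x$, $z$ and $\kappa$ preserves this set and acts by affine maps of $Y\in\mathbb C^2$.

The element $x$ acts trivially, hence so does $A$. So $\Lambda$ acts through a finite group and has a fixed point. But $z$ acts linearly with eigenvalues $\zeta^{\pm1}$, so it fixes only $Y=0$, while $\kappa$ moves $Y=0$. This is a contradiction.

*Case 2: $wb$ is a unit at $v$.* Let $\Gamma_0\supset A$ be the kernel of $\Gamma\to\bar\Lambda$. Let $n$ be maximal such that every $g\in\Gamma_0$ is congruent to $\pm I$ modulo $t^n$, and write
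$$g\equiv\pm\big(I+t^n\theta(g)\big)\pmod{t^{n+1}}.$$
Then $\theta:\Gamma_0\to\mathfrak{sl}_2(\mathbb C)$ is a non-zero homomorphism, equivariant under conjugation by $\Gamma$.

Since $A$ has finite index, the span $W$ of the image of $\theta$ is spanned by $\theta(x)$ and $\theta(x')$. These equal $cH$ and $c\bar H'$ for a single constant $c$, necessarily non-zero. So they are a basis of $W=\mathbb CH\oplus\mathbb CJ$.

Both $\bar y$ and $\bar\kappa$ preserve $W$, hence so does $\bar z$. This forces $\zeta=-1$, and $\bar z$ has determinant $-1$ on $W$. So does $\bar\kappa$, which interchanges $H$ and $\bar H'$. Therefore $\bar y$ acts on $W$ with determinant $1$ and finite order. It acts non-trivially, since it sends $\bar H'$ to $H$. So it has no eigenvalue $1$.

Since $\Gamma$ has a cusp, there is a non-zero homomorphism $\Gamma\to\mathbb C$. Its restriction to $\Gamma_0$ is non-zero and is determined by its values on $x,x'$. So this restriction equals $\phi\circ\theta$ for a non-zero linear form $\phi$ on $W$. The form $\phi$ is $\bar y$-invariant, which is a contradiction. This proves Step 3.

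**Step 4. Conclusion.**

The group $\langle X,Z\rangle\subset E^*$ has rank one. Hence $X=T^m$ and $Z=\alpha T^n$, for some non-constant $T\in E$, root of unity $\alpha$, and integers $m\ge1$ and $n$.

The function $T$ takes every value. By Step 3, $\alpha\omega^n=1$ for every $m$-th root of unity $\omega$. So $\alpha=1$ and $m\mid n$. Then $z=x^{n/m}$ in $\mathrm{PSL}_2(E)$, and the involution $\kappa=z^{-1}y$ lies in the torsion-free group $\Gamma$. This contradiction proves Theorem C. ∎

## 3. Two inequalities for free Kleinian groups

The next lemma is a form of the Culler–Shalen paradoxical decomposition [CS2]. We obtain it for every rank-two free Kleinian group by the amenability argument of Furstenberg and Zimmer [Zi, §4.3].

**Lemma 3.1.** Let $g,h$ freely generate a Kleinian group $F$. There are measurable functions $f_s:S^2\to[0,1]$, for $s\in\{g^{\pm1},h^{\pm1}\}$, such that almost everywhere
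$$\sum_sf_s=1,\qquad f_s(s\zeta)=1-f_{s^{-1}}(\zeta).$$

*Proof.* We first solve these equations on $G$, with $F$ acting on the left. Fix a Borel fundamental domain $\mathcal D$ and an infinite reduced word $\omega$. On $\gamma\mathcal D$, put $f_s=1$ if the reduced form of $\gamma\omega$ begins with $s$, and $f_s=0$ otherwise.

So the $[0,1]$-valued solutions form a non-empty, convex, weak\*-compact subset of $L^\infty(G)^4$. The group $G$ acts on it continuously by right translation. The stabilizer $G_\infty$ of $\infty$ is solvable, hence amenable, and so it fixes a solution. That solution descends to $G/G_\infty=S^2$. ∎

### Proof of Theorem A(1)

**Lower bound.** Equality in the log 3 theorem would require four round caps to tile the sphere. Overlaps of caps were exploited earlier in [CHS]. We use the four-point case of Fejes Tóth's moment theorem [FT]:

> If $p$ is continuous and decreasing on $[0,\pi]$, then $\int_{S^2}\max_{1\le i\le4}p(\angle(\zeta,\zeta_i))\,d\zeta$ is largest when the $\zeta_i$ are the vertices of a regular tetrahedron.

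Let $d>\mu_*$. Choose $P$ and free generators $g,h$ of a Kleinian group with $d_P(g),d_P(h)\le d$. Let $\nu_Q$ be the visual probability measure from $Q$. The functions $\phi_s(Q)=\int f_s\,d\nu_Q$ are harmonic, and
$$\sum_s\phi_s(sP)=\sum_s\big(1-\phi_{s^{-1}}(P)\big)=3.$$

By the maximum principle, there are points $Q_s$ at distance exactly $d$ from $P$ with $\phi_s(Q_s)\ge\phi_s(sP)$. Let $\zeta_s$ be the direction of $Q_s$ from $P$. Then $d\nu_{Q_s}/d\nu_P=p(\angle(\zeta,\zeta_s))$, where $p(\vartheta)=(\cosh d-\sinh d\cos\vartheta)^{-2}$. Hence
$$3\le\int\max_s p(\angle(\zeta,\zeta_s))\,d\nu_P\le4\nu_Q(\Delta).$$
Here $\Delta$, as seen from $P$, is the equilateral spherical triangle with angles $2\pi/3$. The point $Q$ lies at distance $d$ from $P$, in the direction of the centre of $\Delta$.

Each face of the cone from $P$ over $\Delta$ is a sector of half-angle $\alpha_0=\arccos(1/\sqrt3)$, and makes the angle $\alpha_0$ with $PQ$. Let $Q'$ be the foot of the perpendicular from $Q$ to a face, and put $q=d(Q,Q')$. Then
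$$\sinh q=\sqrt{2/3}\,\sinh d,\qquad \tanh d(P,Q')=\frac{\tanh d}{\sqrt3}.$$
The corresponding side of $\Delta$ subtends an angle $2\alpha$ at $Q'$, where
$$\cos\alpha=\frac{\cos\alpha_0-\tanh d(P,Q')}{1-\cos\alpha_0\tanh d(P,Q')}=\frac{\sqrt3\,(1-\tanh d)}{3-\tanh d}.$$

Seen from $Q$, this side is a concave circular arc of total geodesic curvature $-2\alpha\tanh q$. By Gauss–Bonnet, $4\pi\nu_Q(\Delta)=\pi+6\alpha\tanh q$. So $\alpha\tanh q\ge\pi/3$ for every $d>\mu_*$, and by continuity also for $d=\mu_*$.

For $d=1.107$ we find $\alpha=1.41485\ldots$ and $\tanh q=0.73997\ldots$. Their product is less than $1.415\cdot0.74=1.0471<\pi/3$. Thus $\mu_*>1.107$.

**Upper bound.** Let $\omega=e^{2\pi i/3}$. The figure-eight knot group is generated by the conjugate elements [Ri]
$$a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\-\omega&1\end{pmatrix}.$$
Put $g=ab^{-1}$ and $h=ab^{-1}a^{-1}b$. Then $\operatorname{tr}g=\operatorname{tr}g^{-1}h=2+\omega$ and $\operatorname{tr}h=2+\bar\omega$. The complex distance $\delta$ between their axes satisfies
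$$\cosh^2\delta=\frac{(\operatorname{tr}g\operatorname{tr}h-2\operatorname{tr}g^{-1}h)^2}{(\operatorname{tr}^2g-4)(\operatorname{tr}^2h-4)}=-\frac3{13},$$
so $\cosh\operatorname{Re}\delta=4/\sqrt{13}$.

The elements $g,h$ do not commute, and they lie in the commutator subgroup, which has infinite index. By (F1) they freely generate a free group. Both move the midpoint of the common perpendicular by the distance $d$ given by
$$4\cosh d=|\operatorname{tr}^2g|+|\operatorname{tr}^2g-4|\cosh\operatorname{Re}\delta=3+4.$$
So $\mu_*\le\operatorname{arccosh}(7/4)$. ∎

### A collar inequality

**Proposition 3.2.** Let $g,h$ be loxodromic elements of translation length $\ell$ that freely generate a Kleinian group. If their axes are at distance $D$, then
$$\cosh D\ge\tfrac12\coth(\ell/2).$$

*Proof.* Let $\omega_g$ be the area form $dA(z)/|z|^2$, in a coordinate in which $g$ fixes $0$ and $\infty$. It is $g$-invariant, and a fundamental annulus has area $2\pi\ell$. Define $\omega_h$ in the same way.

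Put $f=f_h+f_{h^{-1}}$. Lemma 3.1 gives $f=f_g\circ g-f_g$, so $\sum_{n\in\mathbb Z}f\circ g^n\le1$ by telescoping. Hence $\int f\,\omega_g\le2\pi\ell$. Symmetrically, $\int(1-f)\,\omega_h\le2\pi\ell$. Therefore
$$\int_{S^2}\min(\omega_g,\omega_h)\le4\pi\ell.$$

Put $B=e^{-D}$. Normalize so that the axes end at $\pm\sqrt B$ and $\pm e^{i\psi}/\sqrt B$. The two densities are then
$$\frac{4B}{|z^2-B|^2}\qquad\text{and}\qquad\frac{4B}{|Bz^2-e^{2i\psi}|^2}.$$
Write $z^2=\rho e^{i\varphi}$. For fixed $\rho$, the superlevel sets of these densities are arcs centred at $\varphi=0$ and $\varphi=2\psi$, with lengths independent of $\psi$. Such arcs overlap least when their centres are antipodal. So the integral is least when $2\psi=\pi$.

In that case put $\rho=\tan(\vartheta/2)$ and $k=1/\cosh D$. Then
$$\max\big(|z^2-B|^2,\,|Bz^2+1|^2\big)=\tfrac12(1+B^2)(1+\rho^2)(1+|Y|),$$
where $Y=\sqrt{1-k^2}\cos\vartheta+k\cos\varphi\sin\vartheta$. The measure $dA(z)$ pushes forward to $\frac14(1+\rho^2)\,d\vartheta\,d\varphi$.

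For fixed $\varphi$ we have $Y=\cos\sigma\cos(\vartheta-\vartheta_0)$, where $\sigma=\arcsin(k|\sin\varphi|)$. Hence $\int_0^\pi d\vartheta/(1+|Y|)=2\sigma/\sin\sigma$. With $c_n=4^{-n}\binom{2n}n\ge2^{-n}$, we obtain
$$\ell\ge\frac k{4\pi}\int_0^{2\pi}\!\!\int_0^\pi\frac{d\vartheta\,d\varphi}{1+|Y|}=\frac1{2\pi}\int_0^{2\pi}\frac{\arcsin(k\sin\varphi)}{\sin\varphi}\,d\varphi=\sum_{n\ge0}\frac{c_n^2k^{2n+1}}{2n+1}\ge2\operatorname{artanh}\frac k2.$$
This is the stated inequality. ∎

By Theorem C, the inequality applies to any two distinct lifts of a closed geodesic in a non-compact manifold.

## 4. Non-compact manifolds

Put $S=0.1474$, which exceeds $\sinh^2(3/8)=0.14734\ldots$. For $0\le b<S$ define
$$L(b)=\frac14\sqrt{1+\frac1{S-b}}-\frac12-S.$$

**Lemma 4.1.** We have $L(b)>0$, and
$$\frac b{L(b)}\le\frac1{3.8},\qquad\frac b{L(b)^2}\le2.2,\qquad\frac b{L(b)}\le0.4-2b.$$

*Proof.* With $a=S-b$ we have $L'(b)=1/\big(8\sqrt{a^3(1+a)}\big)$, so $L$ is convex. Also
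$$L(0.048)=0.18402\ldots,\qquad L'(0.048)=3.804\ldots,$$
$$L(0.02)=0.09629\ldots,\qquad L'(0.02)=2.5889\ldots.$$
The tangent lines at these two points give $L(b)\ge3.8b$ and $L(b)\ge0.0445+2.58b$. By the AM–GM inequality, the second gives $L(b)^2\ge0.459b\ge b/2.2$.

Put $w=\sqrt{1+1/a}$. The last assertion is equivalent to $w-0.4/(0.2-b)\ge4S$. By AM–GM,
$$0.2-b=\frac{0.0526w^2+0.9474}{w^2-1}\ge\frac{0.446w}{w^2-1}.$$
So $w-0.4/(0.2-b)\ge0.1w+0.9/w\ge0.6>4S$. ∎

**Proposition 4.2.** If $M$ is non-compact, then $\mu(M)\ge2\operatorname{arsinh}\sqrt S>3/4$.

*Proof.* Suppose that $x_1,x_2\in\Gamma$ do not commute, and that $\sinh^2(d_P(x_i)/2)<S$ for $i=1,2$. They are not both parabolic: otherwise, by Shimizu's lemma, the horoballs $\{Q:\sinh^2(d_Q(x_i)/2)<1/4\}$ would be disjoint.

*The constraints.* Assume first that both are loxodromic, with translation lengths $\ell_i$ and rotation angles $\theta_i$. Put
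$$a_i=\sinh^2(\ell_i/2),\qquad u_i=a_i+\sin^2(\theta_i/2)\le1+a_i.$$
At distance $r$ from the axis of $x_i$ we have $\sinh^2(d_Q(x_i)/2)=a_i+u_i\sinh^2r$.

Let $r_i$ be the distance from $P$ to the axis of $x_i$, and set
$$b_i=u_i\sinh^2r_i,\qquad\delta=r_1+r_2,\qquad W_i=u_i\sinh^2\delta,\qquad U=u_1u_2\sinh^2\delta.$$
Thus $a_i+b_i<S$.

Let $O$ be the point of the axis of $x_1$ nearest to $P$. It is within $\delta$ of the axis of $x_2$. So the distance $D$ between the axes of $x_1$ and $x_2^{-1}x_1x_2$ satisfies
$$\sinh^2(D/2)\le\sinh^2(d_O(x_2)/2)\le a_2+W_2.\tag{1}$$

By Theorem C these two conjugates freely generate a free group. Apply the bound $\mu_*\ge\log3$ at the midpoint of their common perpendicular. Since $\sinh^2(\frac12\log3)=\frac13$, it gives $a_1+u_1(a_2+W_2)\ge\frac13$. Hence $U\ge\frac43-(1+a_1)(1+a_2)$, and so
$$U\ge0.0168+1.1474(b_1+b_2)-b_1b_2>0.\tag{2}$$

Proposition 3.2 and (1) give $1+2(a_2+W_2)\ge\frac12\sqrt{1+1/a_1}$. This inequality and its symmetric counterpart yield
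$$W_2\ge b_2+L(b_1),\qquad W_1\ge b_1+L(b_2).\tag{3}$$

Now assume that $x_1$ is loxodromic and $x_2$ is parabolic. Put $a_2=0$ and $b_2=\sinh^2(d_P(x_2)/2)$. Choose a large number $r_2$, put $u_2=b_2/\sinh^2r_2$, and define $\delta,W_i,U$ as before. Then (1) still holds, because
$$\sinh^2(d_O(x_2)/2)\le b_2e^{2r_1}\le W_2.$$
So (2) and the first inequality of (3) follow as before. The second inequality of (3) holds for large $r_2$, since $W_1\to\infty$.

*The contradiction.* Conditions (2) and (3) are symmetric in the indices, so we may assume $b:=b_1\ge b_2$. Put
$$\xi=\frac{b_1}{W_1-b_1}\le\frac{b_1}{L(b_2)},\qquad\eta=\frac{b_2}{W_2-b_2}\le\frac{b_2}{L(b_1)},\qquad h=\frac{b_1b_2}U.$$
Dividing the addition formula for $\sinh(r_1+r_2)$ by $\sinh\delta$ gives
$$1=\sqrt{\frac\xi{1+\xi}+h}+\sqrt{\frac\eta{1+\eta}+h}.$$
Squaring twice and clearing denominators, we get
$$1=6\xi\eta+3\xi^2\eta^2+4\xi\eta^2+4\xi^2\eta+4h(1+\xi)^2(1+\eta)^2.\tag{4}$$

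Put $t=0.4-2b$. Lemma 4.1 gives
$$\eta\le t,\qquad\xi\eta\le\frac t{3.8},\qquad\xi^2\eta\le2.2\,bt,$$
and
$$4h(1+\xi)^2\le\frac bU\big(4b_2+2.11b+8.8b^2\big)\le b(2.3+7b).$$

To verify the last inequality, consider $(2.3+7b)U-(4b_2+2.11b+8.8b^2)$, with $U$ replaced by its lower bound (2). This expression decreases in $b_2$, because $1.1474(2.3+7b)<4$. At $b_2=b$ it equals
$$0.03864-0.71436b+4.9636b^2-7b^3\ \ge\ 0.038-0.72b+3.9b^2\ >\ 0.$$

Substituting these bounds in (4) gives
$$\begin{aligned}1&\le1.58t+1.27t^2+8.8bt+b(2.3+7b)(1+t)^2\\&=0.8352+2.836b-11.68b^2-30b^3+28b^4.\end{aligned}$$
Since $0\le b<S$, we have $30b^3-28b^4\ge25b^3\ge0.48b-0.0256$. The last expression is the tangent line to $25b^3$ at $b=0.08$. Therefore
$$1\le0.8608+2.356b-11.68b^2<0.98,$$
which is a contradiction. ∎

## 5. The finiteness statements

The following limit argument is Shalen's [S1, S2].

**Lemma 5.1.** Let $\mu<\mu_*$, and let $M_n=\mathbb H^3/\Gamma_n$ be infinitely many distinct manifolds with $\mu(M_n)<\mu$. After conjugating and passing to a subsequence, there exist:

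- a torsion-free lattice $\Gamma$ with $\mu(\mathbb H^3/\Gamma)\le\mu$;
- homomorphisms $\rho_n:\Gamma\to\Gamma_n$ that converge to the inclusion $\Gamma\subset G$, none of which is conjugate to it.

*Proof.* Conjugate so that non-commuting $x_n,y_n\in\Gamma_n$ move a fixed point $P$ by less than $\mu$. Pass to a subsequence with $x_n\to x$ and $y_n\to y$.

By (F2), $\Gamma=\langle x,y\rangle$ is discrete and non-elementary, and $x\mapsto x_n$, $y\mapsto y_n$ defines $\rho_n$ for large $n$. A torsion element of $\Gamma$ is killed by every $\rho_n$, and so is trivial. Since $\mu<\mu_*$, the group $\Gamma$ is not free on $x,y$. By (F1) it is a lattice.

A lattice lies in only finitely many Kleinian groups [Wa]. So only finitely many $\rho_n$ are conjugate to the inclusion. ∎

### Proof of Theorem B

The first assertion is Proposition 4.2. If the second fails, apply Lemma 5.1 with $\mu=3/4$. By Proposition 4.2 the lattice $\Gamma$ is cocompact. The $\rho_n$ then contradict local rigidity (F3). ∎

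### Proof of Theorem A(2)

The height argument below is Habegger's method [Ha], as applied to Dehn filling by Jeon [Je]. We give it in full so as not to depend on that preprint.

Suppose the assertion fails, and apply Lemma 5.1. For large $n$, lift $\rho_n$ to $\mathrm{SL}_2(\mathbb C)$ so that $\rho_n\to\rho_0$. By (F3), $\Gamma$ has $k\ge1$ cusps. In the notation of (F3), let
$$P_n=(e^{u_1},e^{v_1},\dots,e^{u_k},e^{v_k})\in(\mathbb C^*)^{2k}$$
be the eigenvalue point of $\rho_n$. Write $(X_1,Y_1,\dots,X_k,Y_k)$ for the coordinates of this torus, and $\mathrm h$ for the absolute logarithmic Weil height.

Then $P_n\to\mathbf 1$ and $P_n\ne\mathbf 1$, and the coordinates of $P_n$ have degree at most $4D$. By Northcott's theorem, $\mathrm h(P_n)\to\infty$.

A discrete subgroup of $\mathbb C^*$ has rank at most one. So for each $i$, the point $P_n$ satisfies a relation $X_i^pY_i^q=1$ with $(p,q)\in\mathbb Z^2\setminus\{0\}$. (If $u_i=0$, then $v_i=0$ and any relation will do.) Pass to a subsequence along which the unit vectors in these directions converge to $(p_i,q_i)\in\mathbb R^2$.

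*A variety containing the points.* Let $Z\subset\mathrm{Hom}(\Gamma,\mathrm{SL}_2(\mathbb C))\times(\mathbb C^*)^{2k}$ be a minimal Zariski closed set containing infinitely many $(\rho_n,P_n)$, and keep only those terms. Then $Z$ is irreducible and contains $(\rho_0,\mathbf 1)$. The condition that $P$ lists eigenvalues of $\rho$ on common eigenvectors is Zariski closed, so it holds throughout $Z$.

Let $V$ be the Zariski closure of the projection of $Z$ to the torus. It is the closure of $\{P_n\}$, so it is defined over $\overline{\mathbb Q}$. It is irreducible, of some dimension $r\ge1$. Each proper closed subset of $V$ contains only finitely many $P_n$.

The projection $Z\to V$ is a submersion on a dense open set. Hence, arbitrarily near $\mathbf 1$, the smooth locus of $V$ has a non-empty open subset $\Omega$ such that $\log\Omega$ lies in the graph $v_i=u_i\tau_i(u)$.

Near $0$, the linear forms $\psi_i=p_iu_i+q_iv_i$ are coordinates on this graph, because $p_i+q_i\tau_i(0)\ne0$. After renumbering and shrinking $\Omega$, the map $\psi=(\psi_1,\dots,\psi_r)$ is a coordinate system on $\log\Omega$. For a positive integer $N$ define
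$$\varphi_N=\big(X_i^{\lfloor Np_i\rfloor}Y_i^{\lfloor Nq_i\rfloor}\big)_{1\le i\le r}:V\to(\mathbb C^*)^r.$$

*An upper bound.* At $P_n$, the function $(p,q)\mapsto\mathrm h(X_i^pY_i^q)$ extends to a seminorm on $\mathbb R^2$ bounded by $(|p|+|q|)\,\mathrm h(P_n)$. It vanishes on a line whose direction tends to $(p_i,q_i)$. So, for fixed $N$ and all large $n$,
$$\mathrm h(\varphi_N(P_n))\le3r\,\mathrm h(P_n).\tag{5}$$

*A lower bound.* On $\log\Omega$ we have $\varphi_N=\exp(N\psi^{(N)})$, where the linear maps $\psi^{(N)}$ tend to $\psi$. For large $N$, the image of $N\psi^{(N)}$ therefore contains a ball of radius proportional to $N$. Counting translates by $2\pi i\mathbb Z^r$ shows that $\varphi_N$ is dominant, of degree at least $c_1N^r$. Here $c_1>0$ is independent of $N$.

Let $H,H'$ be the two hyperplane classes on the closure of the graph of $\varphi_N$ in $\mathbb P^{2k}\times\mathbb P^r$. Then $H'^r\ge c_1N^r$. Since $\varphi_N$ is given by polynomials of degree $O(N)$, Bézout's theorem gives $H\cdot H'^{r-1}\le c_2N^{r-1}$, with $c_2$ independent of $N$.

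Siu's criterion [La, Theorem 2.2.15] says that if $D_1,D_2$ are nef on a projective variety of dimension $r$ and $D_1^r>rD_1^{r-1}\cdot D_2$, then $D_1-D_2$ is big. So we may fix $N$ such that $H'-(3r+1)H$ is big. A positive multiple of this class is effective, and therefore
$$\mathrm h(\varphi_N(P))\ge(3r+1)\,\mathrm h(P)-C$$
for all algebraic $P$ outside a proper closed subset of $V$.

Together with (5), this gives $\mathrm h(P_n)\le C$ for large $n$, which is a contradiction. ∎

## 6. Sharpness: proof of Theorem A(3)

We use three known theorems.

- Every discrete faithful representation of a finitely generated free group in $G$ is a limit of faithful convex cocompact ones [NS, Oh].
- Every convex cocompact Kleinian group has arbitrarily small quasiconformal deformations that lie in cocompact Kleinian groups [Br].
- Finitely generated subgroups of cocompact Kleinian groups are separable [Ag].

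Let $\mu>\mu_*$. By the first two theorems, some cocompact Kleinian group $\Lambda$ contains a rank-two free group $F=\langle x,y\rangle$ with $\max(d_P(x),d_P(y))<\mu$ for some $P$.

By the third, the closure $\overline F$ of $F$ in the profinite completion $\widehat\Lambda$ is the free profinite group $\widehat F$, which is torsion-free. The group $\Lambda$ has finitely many conjugacy classes of non-trivial torsion elements. Their $\widehat\Lambda$-conjugates form a compact set disjoint from $\overline F$, and hence from some open subgroup containing $\overline F$. So $F$ lies in a torsion-free subgroup $\Lambda_1$ of finite index in $\Lambda$.

Since $F$ is separable and has infinite index, it lies in subgroups of $\Lambda_1$ of arbitrarily large finite index. These give infinitely many closed manifolds with $\mu(M)<\mu$. Their trace fields are subfields of the trace field of $\Lambda_1$, which is a number field and so has finitely many subfields. Infinitely many of these manifolds therefore have the same trace field. ∎
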